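\documentclass{article}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\newcommand*{\cA}{\mathcal{A}}
\newcommand*{\bits}{\{0,1\}}
\newcommand*{\eps}{\varepsilon}
\newcommand*{\one}{\mathbf{1}}
\newcommand*{\gh}{\hat{g}}
\newcommand*{\Nh}{\hat{N}}
\newcommand*{\Hmax}{H_{\mathrm{max}}}
\DeclareMathOperator{\ExpE}{E}
\DeclareMathOperator{\im}{im}

\title{On the Length of Universal One-Way Hash Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  Suppose that all we have is a one-way function on $n$ bits. How short
  can we make a fingerprint of a message, if it should be infeasible to
  find a second message with the same fingerprint? Since 2010, the best
  constructions of such \emph{universal one-way hash functions} have
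  had key and output length $\tilde O(n^7)$, or $\tilde O(n^5)$ with
  non-uniform advice. We give a uniform black-box construction with key
  and output length $O(n^{3+\eps})$, for every $\eps>0$. This almost
  matches the best known seed length of pseudorandom generators. The
  main tool is a way to flatten an entropy gap which needs much less
  randomness than independent repetition. As a general transformation
  from inaccessible entropy to hashing, our construction has optimal
  output length up to the factor $n^\eps$.
\end{abstract}

\section{Introduction}

\subsection{Universal one-way hashing and inaccessible entropy}

Universal one-way hash functions (UOWHFs) were defined by Naor and
Yung~\cite{NY}, who used them to build digital signatures.
Rompel~\cite{Rom} proved that they can be obtained from any one-way
function (see also~\cite{KK}). A basic measure of such a construction is
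the length of its key and output, as a function of the input length $n$
on which the one-way function is assumed to be hard.

Let $H_K:\bits^m\to\bits^\ell$ be a keyed function. An adversary
\emph{finds a target collision} if it first outputs a message $M$, then
receives a uniform key $K$, and finally outputs $M'\neq M$ with
$H_K(M')=H_K(M)$. An efficiently computable family with $\ell<m$ is a
\emph{UOWHF} if efficient adversaries achieve this only with negligible
probability.

Haitner, Holenstein, Reingold, Vadhan, and Wee~\cite{HHRVW} showed that
UOWHFs can be built from any function for which \emph{some} of the
collisions are hard to find. We use the following form of their notion
of inaccessible entropy. Logarithms are binary, and inputs are uniform
unless stated otherwise.

\begin{definition}
  A \emph{marked function on $n$ bits} is a function
  $F:\bits^n\to\bits^n$ together with sets $\cA_F(x)$ such that
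  $x\in\cA_F(x)\subseteq F^{-1}(F(x))$. A pair $(x,x')$ is a \emph{hard
  collision} if $F(x')=F(x)$ and $x'\notin\cA_F(x)$. We write
  \[
    r_F(x):=n-\log|F^{-1}(F(x))|\,,\quad
    a_F(x):=n-\log|\cA_F(x)|\,,\quad
    \Delta_F:=a_F-r_F\,.
  \]
  The \emph{gap} of $F$ is $\ExpE_x[\Delta_F(x)]$.
\end{definition}

Thus $0\le r_F\le a_F\le n$, and the mean of $r_F$ is the Shannon
entropy of the output of $F$. One-way functions yield marked functions
with a small gap. The next statement is, in a slightly stronger form,
due to~\cite{HHRVW}. A proof is included in Appendix~\ref{sec:base}.

\begin{proposition}\label{prop:base}
  Let $f:\bits^n\to\bits^n$ satisfy
  $\Pr_{x,x'}[f(x)=f(x')]\le\frac12$. There is a marked function $F$ on
  $4n+\lceil\log(n+1)\rceil$ bits with gap at least $\frac1{40n}$, which
  is computed by a fixed efficient algorithm with one call to $f$. An
  algorithm which extends a uniform $\xi$ to a hard collision
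  $(\xi,\xi')$ with probability $p$ can be used, in a black-box way, to
  invert $f$ with probability at least $p$.
\end{proposition}

\subsection{Contributions of this paper}

In the theorems below, $\eps\in(0,1]$ and $c\ge1$ are arbitrary
constants, and $n$ is sufficiently large. Polynomials and the constants
in $O(\cdot)$ may depend on $\eps$ and $c$. Our main result is the
following.

\begin{theorem}\label{thm:main}
  There is a polynomial-time oracle algorithm which, given $n$,
  $1\le\kappa\le n$, $m\le n^c$, and any $f:\bits^n\to\bits^n$, computes
  a keyed function $H_K$ on $m$-bit messages whose key and output have
  length
  \[
    O(\kappa\, n^{3+\eps})\ .
  \]
  A uniform polynomial-time black-box reduction turns any adversary which
  finds a target collision with probability $p$ into an algorithm which
  inverts $f$ with probability at least $(p-2^{-\kappa})/n^{O(1)}$.
\end{theorem}

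Taking $\kappa=\lceil\log^2 n\rceil$ and $m=n^5$, we see that every
one-way function on $n$ bits gives a UOWHF with key and output length
$O(n^{3+\eps})$, for every $\eps>0$.

Theorem~\ref{thm:main} follows from a purely information-theoretic
statement. Consider a deterministic algorithm which makes a fixed number
of calls to a marked function $F$. A pair of its inputs \emph{exposes} a
hard collision if, for some $i$, the $i$th queries of the two
evaluations form a hard collision of $F$.

\begin{theorem}\label{thm:hash}
  There is a polynomial-time oracle algorithm which, given $n$,
  $\delta\in[n^{-2},n]$, $1\le\kappa\le n$, and $m\le n^c$, computes a
  keyed function $H_K$ on $m$-bit messages whose key and output have
  length $O(\kappa\, n^{2+\eps}/\delta)$. If the oracle is a marked
  function on $n$ bits with gap at least $\delta$, then the following
  holds for each message $M$.
  \begin{enumerate}
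  \item Except with probability $2^{-\kappa}$ over $K$, every pair
    $(M,M')$ with $M'\ne M$ and $H_K(M')=H_K(M)$ exposes a hard
    collision.
  \item Given $M$, $i$, and $\xi\in\bits^n$, one can efficiently sample
    a key $K$ for which the $i$th query of $H_K(M)$ is $\xi$, in such a
    way that $K$ is uniform if $\xi$ is.
  \end{enumerate}
\end{theorem}

The difficult part is to convert a gap which holds on average into one
which holds for almost every input. If $g:\bits^N\to\bits^N$ is computed
with calls to $F$, we always give it the marking
\[
  \cA_g(x):=\{x' : g(x')=g(x),\text{ and $(x,x')$ exposes no hard
  collision}\}\ .
\]
We call a keyed function $g_K$ \emph{plantable} if, given $i$ and $\xi$,
one can efficiently sample a pair $(K,x)$ for which the $i$th query of
$g_K(x)$ is $\xi$, in such a way that $(K,x)$ is uniform if $\xi$ is.

\begin{theorem}\label{thm:flat}
  There is a polynomial-time oracle algorithm which, given $n$ and
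  $\delta\in[n^{-2},n]$, computes a plantable function
  $g_K:\bits^N\to\bits^N$, where $N$ and $|K|$ are
  $O(n^{2+\eps}/\delta)$. If the oracle is a marked function on $n$ bits
  with gap at least $\delta$, then at least an $n^{-\eps}$ fraction of
  the keys satisfy
  \begin{equation}\label{eq:flat}
    \Pr_x\bigl[\,|\im g_K|\cdot|\cA_{g_K}(x)|>2^{N-n}\bigr]\le n^{-c}\ .
  \end{equation}
\end{theorem}

For comparison, the smooth max-entropies of any function $g$ of a
uniform $N$-bit string $X$ obey
$\Hmax^0(g(X))+\Hmax^\eta(X|g(X))\ge N+\log(1-\eta)$.
By~\eqref{eq:flat}, the corresponding sum drops to $N-n$ once hard
collisions are left out of the count.

Theorem~\ref{thm:flat} is proven in Section~\ref{sec:flat}, and the other
two theorems in Section~\ref{sec:hash}. Section~\ref{sec:tight} shows
that Theorem~\ref{thm:hash} requires output length $\Omega(n^2/\delta)$
(Theorem~\ref{thm:tight}).

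Two limitations should be mentioned. First, we save length but not time:
the number of calls to $f$ is $n^{c+2^{O(1/\eps)}}$, far more than in
earlier constructions. Second, the lower bound concerns general marked
functions. We do not prove that the exponent $3$ in
Theorem~\ref{thm:main} is optimal.

\subsection{Related work and proof technique}

Rompel's construction has output length $\tilde O(n^8)$ and key length
$\tilde O(n^{12})$. In~\cite{HHRVW}, both are reduced to
$\tilde O(n^7)$, and to $\tilde O(n^5)$ if an estimate of the entropy of
$F$ is given as advice. It is left open there how to avoid trying all
possible estimates. Mao, Mazor, and Zhang~\cite{MMZ} give a non-adaptive
construction with $O(n^9)$ calls and key length $O(n^{10})$. They also
obtain a relaxed primitive, an almost-UOWHF, from a construction of
pseudorandom generators. For pseudorandom generators themselves, seed
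length $\tilde O(n^3)$ is known~\cite{VZ}. Much shorter UOWHFs exist if
$f$ is regular or nearly so~\cite{AGV,YGLW,MZ}.

The exponent $5$ comes from independent repetition. Holenstein and
Renner~\cite{HR} showed that the smooth entropies of $k$ independent
$n$-bit samples are within $O(n\sqrt k)$ of the Shannon entropy, and that
this is tight in general. The total gap $k\delta$ exceeds this error only
for $k\gtrsim(n/\delta)^2$, which gives length $n^3/\delta^2\approx n^5$.
Chen, G\"o\"os, Vadhan, and Zhang~\cite{CGVZ} proved that black-box
flattening needs quadratically many \emph{calls}. Their result does not
force the calls to use independent randomness, and this is the freedom we
exploit.

We alternate two operations. A \emph{product} of $b$ copies of $g$ adds
the values $r_g$ and multiplies the length by $b$. A \emph{chain} of $s$
copies hashes the output of each copy to the input of the next. It
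essentially takes the minimum of the values $r_g$, and it leaves the
length unchanged. After adding suitable noise, the minimum of
$2^{O(b)}$ sums of $b$ terms fluctuates more than a single term only by a
factor which does not depend on $b$. The gap, on the other hand, grows by
a factor $\Omega(b)$. For a large constant $b$, it therefore catches up
with the fluctuations after the length has grown by about $n/\delta$,
instead of $(n/\delta)^2$. Some care is needed because the gap starts out
much smaller than one bit. The usual additive losses of hashing would
destroy it, so we show that a chain preserves it up to a constant
\emph{factor}.

Several ingredients are known. Chains are the randomized iterate
of~\cite{GKL,HHR}, which was applied to UOWHFs in~\cite{AGV,YGLW}.
Iterated minima of sums describe directed polymers on hierarchical
lattices~\cite{DG,CD}, where fluctuations below the square-root scale are
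a familiar phenomenon; we use no result from that literature. In
Section~\ref{sec:hash}, we avoid estimating the entropy by hashing the
input of one call together with the output of another, following Mazor
and Zhang~\cite{MZ}. We feed the result back, in the spirit
of~\cite{VZ}, and reuse keys according to Shoup's schedule~\cite{Sho}.

\section{Flattening by dependent experiments}\label{sec:flat}

A \emph{random hash function} from $\bits^u$ to $\bits^v$, $v\le u$, is a
uniform polynomial of degree at most two over $\mathrm{GF}(2^u)$,
truncated to $v$ bits. Its key has $3u$ bits, and it is three-wise
independent, i.e., its values at three distinct points are independent
and uniform. By adjusting the constant term, it can be sampled subject to
a prescribed value at one point.

\subsection{Chains and their entropies}

Let $g$ be a function on $N$ bits which is computed with calls to $F$.
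Let $h_1,\dots,h_s:\bits^N\to\bits^N$ be independent random functions,
each of them three-wise independent. The \emph{chain} $C$ of $s$ copies
of $g$ is defined by
\[
  y_0:=x\,,\qquad x_j:=h_j(y_{j-1})\,,\qquad y_j:=g(x_j)\,,\qquad
  C(x):=y_s\,.
\]
We call $(x_1,\dots,x_s)$ the \emph{path} of $x$. For fixed $x$, the
string $x_j$ is uniform and independent of $h_1,\dots,h_{j-1}$, so the
path consists of independent uniform strings. Conditioned on the path,
the functions $h_j$ are still independent, and the values of $h_j$
outside $y_{j-1}$ are uniform and pairwise independent.

\begin{lemma}\label{lem:chain}
  For every $x$,
  \begin{align}
    \ExpE\bigl[2^{-r_C(x)}\bigm|x_1,\dots,x_s\bigr]
      &\le 2^{-N}+\textstyle\sum_j 2^{-r_g(x_j)}\ ,\label{eq:chainr}\\
    \ExpE\bigl[2^{-a_C(x)}\bigm|x_1,\dots,x_s\bigr]
      &\le 2^{-N}+\textstyle\sum_j 2^{-a_g(x_j)}\ .\label{eq:chaina}
  \end{align}
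  Moreover, for all fixed $h_1,\dots,h_s$ and all real $u,v$,
  \begin{equation}\label{eq:chainup}
    \Pr_x\bigl[\min_j r_g(x_j)\le u\text{ and }r_C(x)>u+v\bigr]
    \le s2^{-v}\ .
  \end{equation}
\end{lemma}

\begin{proof}
  Fix $x'\neq x$, and use primes for its evaluation. If $C(x')=C(x)$,
  there is a $j$ with $y'_{j-1}\ne y_{j-1}$ and $x'_j\in g^{-1}(y_j)$. If
  $x'\in\cA_C(x)$, then even $x'_j\in\cA_g(x_j)$ for this $j$. Given the
  path of $x$ and the event $y'_{j-1}\ne y_{j-1}$, the string $x'_j$ is
  uniform. It therefore lies in these two sets with probability
  $2^{-r_g(x_j)}$ and $2^{-a_g(x_j)}$, respectively. Summing over $j$ and
  averaging over $x'$ gives~\eqref{eq:chainr} and~\eqref{eq:chaina},
  where $2^{-N}$ accounts for $x'=x$.

  The inputs with $r_g\le u$ have at most $2^u$ images under $g$, and
  $y_j$ determines $C(x)$. Hence, in the event of~\eqref{eq:chainup},
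  $C(x)$ is one of at most $s2^u$ strings, each of which has probability
  less than $2^{-u-v}$.
\end{proof}

\subsection{Products with noise}

The next definition records how much $r_g$ fluctuates, and how large the
gap is in comparison.

\begin{definition}
  A marked function $g$ is \emph{$(w,G)$-concentrated} if there is a real
  number $\mu$, called its center, such that
  \begin{align}
    \ExpE_x\bigl[2^{|r_g(x)-\mu|/w}\bigr]&\le2\ ,\label{eq:concA}\\
    \ExpE_x\bigl[\min(\Delta_g(x)/w,1)\cdot
       \one\{|r_g(x)-\mu|\le w\}\bigr]&\ge G\ .\label{eq:concB}
  \end{align}
\end{definition}

Centers appear only in the analysis; no algorithm needs to know them. Fix
integers $b\ge16$ and $w\ge1$, and put
\[
  \sigma:=2w\,,\qquad B:=16b\,,\qquad s:=2^{8b}\,.
\]
For a function $g$ on $N$ bits, we define its \emph{noisy product} $\gh$
on $\Nh:=bN+B+\sigma B$ bits as follows. The input consists of $b$ inputs
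$x^1,\dots,x^b$ of $g$, a string of $B$ bits, and a string of $\sigma B$
bits. Let $Z\in\{0,\dots,B\}$ be the number of leading zeros of the
$B$-bit string. The output consists of $g(x^1),\dots,g(x^b)$, the $B$-bit
string, and the last string with its final $\sigma Z$ bits set to zero.
Then
\[
  r_{\gh}=\sum_i r_g(x^i)+B+\sigma B-\sigma Z\,,\qquad
  \Delta_{\gh}=\sum_i\Delta_g(x^i)\,.
\]

\begin{lemma}\label{lem:product}
  Let $g$ be $(w,G)$-concentrated. For a uniform input of $\gh$, write
  $R:=r_{\gh}$ and $D:=\min(\Delta_{\gh}/w,1)$. There is a real number
  $\theta$ such that, for all $v\ge0$,
  \begin{align}
    s\Pr[R\le\theta-v\sigma]&\le2^{-v}\ ,\label{eq:low}\\
    \Pr[R>\theta+v\sigma]^s&\le8\cdot2^{-v}\ ,\label{eq:high}\\
    s\ExpE\bigl[D\cdot\one\{\theta-10\sigma<R\le\theta-9\sigma\}\bigr]
      &\ge\tfrac32\cdot2^{-16}\min(bG,1)\ .\label{eq:gain}
  \end{align}
\end{lemma}

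\begin{proof}
  Let $\mu$ be the center of $g$, and put
  $\rho_i:=(r_g(x^i)-\mu)/\sigma$, $S:=\sum_i\rho_i$, and $Y:=S-Z$. Then
  $R=R_0+\sigma Y$ for a constant $R_0$. By~\eqref{eq:concA},
  $\ExpE[4^{|\rho_i|}]\le2$, so Jensen's inequality shows that
  $z:=\ExpE[2^{-\rho_i}]$ lies in $[2^{-1/2},2^{1/2}]$. We set
  \[
    u_0:=-\log(sz^b)\in[-8.5b,-7.5b]\,,\qquad\theta:=R_0+\sigma u_0\,.
  \]
  Since $\Pr[Z\ge t]\le2^{-t}$ for all real $t$, we have
  $\Pr[Y\le u]\le\ExpE[2^{u-S}]=2^uz^b$. With $u=u_0-v$, this
  is~\eqref{eq:low}.

  For the other two bounds, let $Q$ be the distribution of
  $(x^1,\dots,x^b)$ which has density $2^{-S}/z^b$ with respect to the
  uniform one. The $x^i$ are independent under $Q$. Also,
  $\ExpE_Q[2^{|\rho_i|}]\le2/z\le2^{3/2}$, and so
  $\ExpE_Q|\rho_i|\le\frac32$.

  Let $|v|\le b$ and $u:=u_0+v$. If $|S|\le6b$, then $0\le S-u\le B$. In
  this case $Z=\lceil S-u\rceil$ has probability at least $2^{u-S-2}$, and
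  it implies $u-1<Y\le u$. Hence every nonnegative function $\varphi$ of
  $(x^1,\dots,x^b)$ satisfies
  \begin{equation}\label{eq:tilt}
    s\ExpE\bigl[\varphi\cdot\one\{u-1<Y\le u\}\bigr]
    \ge2^{v-2}\ExpE_Q\bigl[\varphi\cdot\one\{|S|\le6b\}\bigr]\ .
  \end{equation}

  First take $\varphi=1$. By Markov's inequality,
  $Q[|S|\le6b]\ge\frac12$. For $0\le v\le b$, we get
  \[
    \Pr[Y>u_0+v]^s\le\exp(-2^{v-3})\le8\cdot2^{-v}\ .
  \]
  For $b\le v\le18b$, monotonicity gives the bound
  $\exp(-2^{b-3})\le2^{-18b}\le2^{-v}$. For $v\ge18b$, we use
  $\ExpE[4^S]\le2^b$ to obtain
  \[
    \Pr[Y>u_0+v]\le\Pr[S>v-8.5b]\le2^{18b-2v}\le2^{-v}\ .
  \]
  This proves~\eqref{eq:high}.

  Next take $\varphi=D$ and $v=-9$. Let
  $d_i:=\min(\Delta_g(x^i)/w,1)\cdot\one\{|\rho_i|\le\frac12\}$.
  By~\eqref{eq:concB}, $q:=\ExpE_Q[d_i]\ge2^{-1/2}G/z\ge G/2$. As
  $0\le d_i\le1$,
  \[
    D\ge\min\Bigl(\sum_id_i,1\Bigr)
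     \ge\sum_i\frac{d_i}{1+\sum_{j\ne i}d_j}\ .
  \]
  Fix $i$. By Markov's inequality, with $Q$-probability at least
  $\frac12$ we have both $\sum_{j\ne i}d_j\le4bq$ and
  $\sum_{j\ne i}|\rho_j|\le6(b-1)$. This event is independent of $x^i$,
  and together with $d_i>0$ it implies $|S|\le6b$. Therefore
  \[
    \ExpE_Q\bigl[D\cdot\one\{|S|\le6b\}\bigr]
    \ge\frac{bq}{2(1+4bq)}\ge\frac{\min(bG,1)}{20}\ .
  \]
  Now~\eqref{eq:gain} follows from~\eqref{eq:tilt}, because
  $2^{-11}/20\ge\frac32\cdot2^{-16}$.
\end{proof}

\subsection{One level of the construction}

Let $h_1,\dots,h_s:\bits^{w+\Nh}\to\bits^{\Nh}$ be independent random
hash functions. For $e\in\bits^w$, let $C_e$ be the chain of $s$ copies
of $\gh$ which uses the functions $h_j(e,\cdot)$. We define
\[
  g^+(e,x):=(e,C_e(x))\ .
\]
The string $e$ ensures that averages over the input depend only little on
the choice of the hash functions. This will allow all copies of $g^+$ on
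higher levels to share one key.

\begin{lemma}\label{lem:level}
  For every $b\ge16$ there is a $w_0$ with the following property. Let
  $w\ge w_0$ and $G\ge2^{-w/4}$, and let $g$ be $(w,G)$-concentrated.
  Then, with probability at least $\frac12$ over $h_1,\dots,h_s$, the
  function $g^+$ is $\bigl(64w,\,2^{-32}\min(bG,1)\bigr)$-concentrated.
\end{lemma}

\begin{proof}
  Throughout, $w$ is large compared with $b$ and $s$. Take $\theta$ from
  Lemma~\ref{lem:product}. For an input $(e,x)$, let $r$, $a$, and
  $\Delta$ denote the values of $r_{C_e}$, $a_{C_e}$, and $\Delta_{C_e}$
  at $x$. Then $r_{g^+}(e,x)=w+r$ and $\Delta_{g^+}(e,x)=\Delta$, and we
  use $w+\theta$ as the center of $g^+$. Let $R_j$ and $D_j$ be the
  values of $R$ and $D$ at the $j$th element $x_j$ of the path.
  Probabilities are over the input and the hash functions.

  \emph{Fluctuations.} Let $R_*:=\min_jR_j$. By~\eqref{eq:low}
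  and~\eqref{eq:high}, we have
  $\Pr[|R_*-\theta|>v\sigma]\le9\cdot2^{-v}$. By~\eqref{eq:chainr},
  $R_*\le\Nh$, and Markov's inequality,
  \[
    \Pr[r<R_*-v\sigma]\le(s+1)2^{-v\sigma}\ ,
  \]
  and by~\eqref{eq:chainup},
  \[
    \Pr[R_*\le\theta+v\sigma\text{ and }r>\theta+2v\sigma]
    \le s2^{-v\sigma}\ .
  \]
  For $v\ge1$, both right-hand sides are at most $2^{-v}$. Hence
  $\Pr[|r-\theta|>2v\sigma]\le11\cdot2^{-v}$ for all $v\ge0$, and
  \[
    \ExpE\bigl[2^{|r-\theta|/(4\sigma)}\bigr]
    \le1+11\int_0^\infty\tfrac{\ln2}{2}\,2^{-v/2}\,dv=12\ .
  \]
  Except with probability $\frac3{16}$ over the hash functions, the
  average of $2^{|r-\theta|/(4\sigma)}$ over the inputs is thus at most
  $64$. Since $64w=8\cdot4\sigma$ and $64^{1/8}<2$, Jensen's inequality
  then gives~\eqref{eq:concA} for $g^+$, with $64w$ in place of $w$.

  \emph{The gap of a single stage survives.} Define
  \[
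    T_j:=D_j\cdot\one\{\theta-10\sigma<R_j\le\theta-9\sigma
      \text{ and }D_j\ge2^{-w}\}\ ,
  \]
  which is a function of $x_j$. The condition $D_j\ge2^{-w}$ lowers the
  left-hand side of~\eqref{eq:gain} by at most $s2^{-w}$. As
  $G\ge2^{-w/4}$, we obtain
  \begin{equation}\label{eq:tau}
    \tau:=\ExpE\Bigl[\sum_jT_j\Bigr]\ge2^{-16}\min(bG,1)\ .
  \end{equation}
  Put $\theta':=\theta-8\sigma$. By~\eqref{eq:low}, $R$ sometimes exceeds
  $\theta'$, and so $\Nh>\theta'$. Call stage $j$ \emph{good} if
  \begin{equation}\label{eq:good}
    R_i>\theta'\text{ for all }i\ne j\,,\qquad
    \Delta\ge\frac{wD_j}{512}\,,\qquad|r-\theta|\le64w\,.
  \end{equation}
  Fix $(e,x)$ and $j$, and condition on any value of $x_j$ with $T_j>0$.
  We claim that stage $j$ is then good except with probability
  $\frac1{32}$. Write $d:=wD_j=\min(\Delta_{\gh}(x_j),w)$, and note that
  $R_j\le\theta'-2w$.

  By~\eqref{eq:low}, the first condition in~\eqref{eq:good} fails with
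  probability at most $2^{-8}$. For any path on which it holds,
  \[
    2^{-\Nh}+\sum_{i\ne j}2^{-R_i}\le s2^{-\theta'}\le2^{-R_j-w}\ .
  \]
  By Lemma~\ref{lem:chain} and $a_{\gh}\ge r_{\gh}$, the expectations of
  $2^{-a}$ and $2^{-r}$ given such a path are at most $2^{1-R_j-d}$ and
  $2^{1-R_j}$, respectively. Hence, except with a further probability
  $2^{-6}+2^{1-w}$,
  \begin{equation}\label{eq:few}
    2^{-a}\le128\cdot2^{-R_j-d}\qquad\text{and}\qquad r\ge R_j-w\ .
  \end{equation}

  We also need many inputs which collide with $x$ and expose a hard
  collision. Let $I:=\gh^{-1}(y_j)\setminus\cA_{\gh}(x_j)$, and let $p$ be
  the density of $I$. Because $1-2^{-d}\ge\frac12\min(d,1)\ge2^{-w}$,
  \begin{equation}\label{eq:p}
    p\ge2^{-R_j}(1-2^{-d})\ge2^{-R_j-w}\ge2^{w-\theta'}\ .
  \end{equation}
  Let $P$ be the output distribution of the first $j-1$ stages of $C_e$
  on a uniform input. It depends only on $h_1,\dots,h_{j-1}$, which are
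  independent of $x_j$. Call a string $y$ \emph{light} if
  $P(y)\le2^{w/2-\theta'}$. By~\eqref{eq:p}, light strings satisfy
  $P(y)\le2^{-w/2}p$.

  The path of any input through the first $j-1$ stages contains an element
  with $R\le\theta'$ with probability at most $2^{-8}$. If it does not,
  then~\eqref{eq:chainr} and Markov's inequality show that the output of
  these stages is light, except with probability $s2^{-w/2}$. So the
  expected $P$-mass of the strings which are not light is at most
  $2^{-8}+s2^{-w/2}$. Except with probability $2^{-7}+2s2^{-w/2}$, the
  light strings therefore have mass at least $\frac12$, and those
  different from $y_{j-1}$ have mass at least $\frac13$. Fix such
  $h_1,\dots,h_{j-1}$, and consider
  \[
    X:=\sum_{y\ne y_{j-1}\text{ light}}P(y)\cdot\one\{h_j(e,y)\in I\}\ .
  \]
  The indicators are pairwise independent with mean $p$. Thus $X$ has
  mean at least $p/3$ and variance at most $2^{-w/2}p^2$. By Chebyshev's
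  inequality, $X\ge p/4$ except with probability $144\cdot2^{-w/2}$. Every
  input counted by $X$ collides with $x$ under $C_e$, but lies outside
  $\cA_{C_e}(x)$. In this case,
  \begin{equation}\label{eq:many}
    2^{-r}-2^{-a}\ge p/4\ .
  \end{equation}

  Combining \eqref{eq:few}, \eqref{eq:p}, and~\eqref{eq:many}, and using
  the convexity of $t\mapsto2^t$, we get
  \[
    2^{\Delta}=1+\frac{2^{-r}-2^{-a}}{2^{-a}}
    \ge1+\frac{2^d-1}{512}\ge2^{d/512}\ .
  \]
  The same inequalities give $R_j-w\le r\le R_j+w+2$, and so
  $|r-\theta|\le64w$. The excluded events have total probability at most
  $\frac7{256}+O(s2^{-w/2})\le\frac1{32}$, which proves the claim.

  \emph{Fixing the hash functions.} If stage $j$ is good, then $T_i=0$ for
  all $i\ne j$. Hence we always have
  \begin{equation}\label{eq:pointwise}
    \min\Bigl(\frac{\Delta}{64w},1\Bigr)\cdot\one\{|r-\theta|\le64w\}
    \ge2^{-15}\sum_jT_j\cdot\one\{j\text{ is good}\}\ .
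  \end{equation}
  For fixed hash functions, let $\bar T$ and $\bar U$ be the averages over
  $(e,x)$ of $\sum_jT_j$ and of $\sum_jT_j\cdot\one\{j\text{ is not
  good}\}$, respectively. The claim gives $\ExpE[\bar U]\le\tau/32$, so
  $\bar U\le\tau/4$ except with probability $\frac18$.

  Two inputs with different $e$ have independent paths, as they evaluate
  each $h_j$ at distinct points. Thus $\bar T$ has mean $\tau$ and
  variance at most $s^22^{-w}$. By~\eqref{eq:tau} and Chebyshev's
  inequality, $\bar T\ge3\tau/4$ except with probability
  $2^{36}s^22^{-w/2}\le\frac18$. If both bounds hold, the average
  of~\eqref{eq:pointwise} over the inputs is at least
  $2^{-16}\tau\ge2^{-32}\min(bG,1)$, which is~\eqref{eq:concB} for $g^+$.
  Altogether, the hash functions fail with probability at most
  $\frac3{16}+\frac18+\frac18<\frac12$.
\end{proof}

\subsection{Iterating the construction}

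\begin{proof}[Proof (of Theorem~\ref{thm:flat})]
  We build $g_K$ in three steps.

  \emph{Making the gap comparable to the fluctuations.} Let
  \[
    \beta:=32+\lceil200/\eps\rceil\,,\qquad b:=2^\beta\,,\qquad
    L:=\Bigl\lceil\frac{\log(n/\delta)}{\beta-32}\Bigr\rceil\,.
  \]
  Since $n/\delta\le n^3$, we have $2^{32L}=O(n^{\eps/2})$. The function
  $g_0:=F$ is $(n,\delta/n)$-concentrated with center $0$. For $i<L$, let
  $g_{i+1}:=g_i^+$, formed with parameter $64^in$ in place of $w$ and with
  fresh hash functions. All copies of $g_i$ inside $g_{i+1}$ use the same
  key. We apply Lemma~\ref{lem:level} to each level in turn, with the keys
  of the lower levels fixed. With probability at least $2^{-L}$, each
  $g_i$ is $(64^in,G_i)$-concentrated, where
  \[
    G_i:=\min\bigl(2^{(\beta-32)i}\delta/n,\,2^{-32}\bigr)\ge n^{-3}\ .
  \]
  We fix such keys. Then $g_L$ is $(w,\gamma)$-concentrated, with
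  $w:=64^Ln$ and $\gamma:=2^{-32}$.

  The input lengths satisfy $N_{i+1}\le b(N_i+49\cdot64^in)$. As
  $b\ge128$, this implies
  \[
    N_L\le99\,nb^L\le99\,nb\cdot\frac n\delta\cdot2^{32L}
    =O(n^{2+\eps/2}/\delta)\ .
  \]
  The key of $g_L$ has $3s(N_1+\dots+N_L)=O(N_L)$ bits, and $g_L$ makes
  $(bs)^L=n^{2^{O(1/\eps)}}$ calls to $F$.

  \emph{Separating the two entropies.} Let $\Phi_0$ be the plain product
  of
  \[
    k:=\lceil864\gamma^{-2}(c+11)\log n\rceil
  \]
  copies of $g_L$. It acts on $N:=kN_L\le n^5$ bits. Let $\mu$ be the
  center of $g_L$, and put $\tilde a:=r_{g_L}+\min(\Delta_{g_L},w)$. Then
  $\tilde a\le a_{g_L}$ and $\ExpE[\tilde a]\ge\ExpE[r_{g_L}]+\gamma w$.
  Both $X=(r_{g_L}-\mu)/w$ and $X=(\tilde a-\mu)/w$ satisfy
  $\ExpE[2^{|X|}]\le4$. With $\theta:=k(\ExpE[r_{g_L}]+\gamma w/3)$ and
  $\pi:=n^{-c-11}$, Lemma~\ref{lem:chernoff} in
  Appendix~\ref{sec:chernoff} gives
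  \begin{equation}\label{eq:sep}
    \Pr_x[r_{\Phi_0}(x)>\theta]\le\pi\,,\qquad
    \Pr_x[a_{\Phi_0}(x)<\theta+k\gamma w/3]\le\pi\,.
  \end{equation}

  \emph{Shrinking the image.} The few inputs with $r_{\Phi_0}>\theta$ may
  still have far more than $2^\theta$ images. To remove them, let
  $\Phi_{i+1}$ be the chain of two copies of $\Phi_i$, with two fresh
  random hash functions. Again, both copies use the same key. We set
  $d:=\lceil2\log N\rceil$ and $g_K:=\Phi_d$. Note that $2^d\le2n^{10}$,
  and that $K$ has $O(N\log N)=O(n^{2+\eps}/\delta)$ bits in total.

  An evaluation of $\Phi_i$ runs through $2^i$ copies of $\Phi_0$ in
  sequence. Let $\lambda_i$ be the fraction of inputs for which
  $r_{\Phi_0}>\theta$ holds in all of them. Then $\lambda_0\le\pi$, and the
  expectation of $\lambda_{i+1}$ given the key of $\Phi_i$ is
  $\lambda_i^2$. By Markov's inequality,
  $\lambda_{i+1}\le\lambda_i^{3/2}$ except with probability
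  $\lambda_i^{1/2}$. Hence, except with probability
  $d\sqrt\pi\le\frac14$,
  \[
    \lambda_d\le\pi^{(3/2)^d}<2^{-N}\ ,
  \]
  that is, $\lambda_d=0$. Every evaluation of $g_K$ then contains a copy
  of $\Phi_0$ with $r_{\Phi_0}\le\theta$. The output of this copy is one
  of at most $2^\theta$ strings, and it determines the final output. So
  \begin{equation}\label{eq:image}
    |\im g_K|\le2^{d+\theta}\ .
  \end{equation}

  Next, let $q_i(u):=\Pr[a_{\Phi_i}(x)<u]$, where the probability is over
  $x$ and the hash functions of this step. By~\eqref{eq:chaina},
  $a_{\Phi_i}\le N$, and Markov's inequality,
  $q_{i+1}(u-k)\le2q_i(u)+3\cdot2^{-k}$. Together with~\eqref{eq:sep} and
  $2^{-k}\le\pi$, this yields
  \[
    q_d(\theta+k\gamma w/3-dk)\le2^d(\pi+3\cdot2^{-k})\le8n^{-c-1}\ .
  \]
  As $w\ge n$ and $d=O(\log n)$, we have $k\gamma w/3-dk\ge d+n$. Thus,
  except with probability $8/n\le\frac14$ over the hash functions,
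  \[
    \Pr_x\bigl[\,|\cA_{g_K}(x)|>2^{N-\theta-d-n}\bigr]\le n^{-c}\ .
  \]
  With~\eqref{eq:image}, this is~\eqref{eq:flat}. It holds for at least a
  fraction $2^{-L-1}\ge n^{-\eps}$ of all keys.

  It remains to see that $g_K$ is plantable. This is trivial for $F$, and
  we show that each operation preserves it. In a product, with or without
  noise, we plant $\xi$ in the copy which contains the given query, and
  choose the rest of the input uniformly. In a chain whose $j$th stage
  contains the query, we first plant $\xi$ in that stage, which gives the
  shared inner key and $x_j$. We then choose the input of the chain
  (including $e$, if present) and all $h_i$ with $i\ne j$ uniformly, and
  compute $y_{j-1}$. Finally, we choose $h_j$ uniformly subject to
  producing $x_j$ at this point. The distribution is correct because, for
  a uniform key and input, $x_j$ is uniform and independent of the inner
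  key, the input, and the other hash functions. Each operation needs one
  recursive call and polynomial additional time.
\end{proof}

\section{From flat functions to hash functions}\label{sec:hash}

Theorem~\ref{thm:flat} bounds the product of $|\im g|$ and $|\cA_g(x)|$,
but tells us neither factor. The following construction uses only the
product.

Let $g$ be a function on $N$ bits, and let $m=2^J-1$. For $0\le j<J$, the
$j$th \emph{step key} consists of a uniform mask $\alpha_j\in\bits^N$ and
a random hash function $h_j:\bits^{2N}\to\bits^{N-1}$. Let $\nu(i)$ be
the largest $j$ such that $2^j$ divides $i$. Starting from a fixed state
$(y_0,z_0)\in\bits^{2N}$, a message $M\in\bits^m$ is processed bit by
bit. Step $i$ computes
\begin{equation}\label{eq:step}
\begin{aligned}
  u_i&:=z_{i-1}\oplus\alpha_{\nu(i)}\,,\qquad&
  v_i&:=h_{\nu(i)}(y_{i-1},z_{i-1})\,,\\
  y_i&:=g(u_i)\,,& z_i&:=(v_i,M_i)\,.
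\end{aligned}
\end{equation}
The output is $(y_m,z_m)$. The next lemma adapts the argument
of~\cite{Sho}.

\begin{lemma}\label{lem:schedule}
  Fix $g$, the initial state, $M$, and $i$. The state $(y_{i-1},z_{i-1})$
  is independent of step key $\nu(i)$. Moreover, given $u\in\bits^N$, one
  can efficiently sample step keys with $u_i=u$, in such a way that they
  are uniform if $u$ is.
\end{lemma}

\begin{proof}
  We use induction on $J$. Step key $J-1$ occurs only in the middle step
  $i_0:=2^{J-1}$. If $i=i_0$, which covers the case $J=1$, the first claim
  is immediate. For the second, choose everything but $\alpha_{J-1}$
  uniformly and set $\alpha_{J-1}:=u\oplus z_{i-1}$. If $i<i_0$, apply the
  induction hypothesis to the first $i_0-1$ steps, and choose step key
  $J-1$ uniformly.

  Let $i>i_0$. The pair $(u_{i_0},v_{i_0})$ is uniform and independent of
  the step keys $0,\dots,J-2$. Uniform step keys can therefore be
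  generated by choosing first this pair, then the step keys
  $0,\dots,J-2$, and finally step key $J-1$ uniformly subject to producing
  the pair. Once the pair is fixed, the steps after $i_0$ form an instance
  of the construction with $J-1$ step keys and a fixed initial state,
  because $\nu(i)=\nu(i-i_0)$. Both claims follow by applying the
  induction hypothesis to this instance.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:hash})]
  By padding with zeros, we may assume $m=2^J-1\le2n^c$. Let $g$ be the
  keyed function of Theorem~\ref{thm:flat}, with $\eps/3$ and $c+1$ in
  place of $\eps$ and $c$. A \emph{component} is the
  construction~\eqref{eq:step} with initial state zero. Its key consists
  of the key of $g$ and the step keys, and so has $O(n^{2+\eps/3}\log(n)/\delta)$
  bits. The function $H_K$ concatenates the outputs of
  $\lceil2\kappa n^{\eps/3}\rceil$ components with independent keys. Its
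  key and output lengths are as stated.

  Fix $M$, and consider a component in which the key of $g$
  satisfies~\eqref{eq:flat}. For each step $i$ of the evaluation on $M$,
  let
  \[
    U_i:=\bigl\{(y,z)\ne(y_{i-1},z_{i-1}) :
      y\in\im g,\ z\oplus\alpha_{\nu(i)}\in\cA_g(u_i)\bigr\}\ .
  \]
  By Lemma~\ref{lem:schedule}, the state $(y_{i-1},z_{i-1})$, the mask
  $\alpha_{\nu(i)}$, and $h_{\nu(i)}$ are mutually independent. In
  particular, $u_i$ is uniform, so $|U_i|\le2^{N-n}$ except with
  probability $n^{-c-1}$. The set $U_i$ is determined by the state and the
  mask. If it is this small, then $h_{\nu(i)}$ maps one of its elements to
  $v_i$ with probability at most $2^{1-n}$. Since
  $m(n^{-c-1}+2^{1-n})\le\frac12$, with probability at least $\frac12$ we
  have
  \begin{equation}\label{eq:sound}
    v_i\notin h_{\nu(i)}(U_i)\qquad\text{for all }i\ .
  \end{equation}

  Assume~\eqref{eq:sound}, and let $M'\ne M$ have the same output in this
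  component. We use primes for its evaluation. The two states differ after
  any step in which the message bits differ, and they agree at the end.
  So there is an $i\ge2$ such that they differ before step $i$ and agree
  after it. Then $v_i'=v_i$, and thus $(y'_{i-1},z'_{i-1})\notin U_i$. As
  $y'_{i-1}\in\im g$, this means $u'_i\notin\cA_g(u_i)$. But
  $g(u'_i)=g(u_i)$, so $(u_i,u'_i)$, and with it $(M,M')$, exposes a hard
  collision.

  Each component satisfies~\eqref{eq:sound} with probability at least
  $\frac12n^{-\eps/3}$, independently of the others. The probability that
  none does is at most $\exp(-\kappa)$, which proves the first claim.

  For the second claim, locate the component and the step which contain
  the given query. Planting $\xi$ in $g$ yields a key of $g$ and an input
  $u$, and Lemma~\ref{lem:schedule} yields step keys for which $g$ is
  evaluated at $u$ in this step. The keys of the other components are
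  chosen uniformly. If $\xi$ is uniform, then the key of $g$ and $u$ are
  uniform and independent, and so $K$ is uniform.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:main})]
  We apply Theorem~\ref{thm:hash} to the function $F$ of
  Proposition~\ref{prop:base}, with $\delta=\frac1{40n}$. The key and the
  output have length $O(\kappa\,n^{3+\eps})$. Let $t$ be the number of
  calls to $F$.

  The inverter first tries a uniform guess. This succeeds with probability
  $\Pr_{x,x'}[f(x)=f(x')]$, so we may assume that the hypothesis of
  Proposition~\ref{prop:base} holds. It then suffices to extend a uniform
  $\xi$ to a hard collision. We run the adversary to obtain $M$, choose
  $i\in\{1,\dots,t\}$ uniformly, and sample a key $K$ for which the $i$th
  query of $H_K(M)$ is $\xi$. When the adversary answers with $M'$, we
  output the $i$th query of $H_K(M')$.

  For every $i$, the triple $(M,K,M')$ is distributed as in a real attack.
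  It is therefore independent of $i$, and $(M,M')$ exposes a hard collision
  with probability at least $p-2^{-\kappa}$. We thus succeed with
  probability at least $(p-2^{-\kappa})/t$.
\end{proof}

\section{On the Tightness of the Length}\label{sec:tight}

We now show that the first property in Theorem~\ref{thm:hash} cannot be
achieved with output length much below $n^2/\delta$. This remains true
for keys of any length, and for exponentially many calls. The example is
a random function whose gap is carried by a small random set of inputs.

\begin{theorem}\label{thm:tight}
  Let $n$ be even and sufficiently large, and let
  $n^{-2}\le\delta\le n/4$. Let $H_K:\bits^m\to\bits^\ell$, $m>\ell$, be
  computed with $t\le2^{n/8-1}$ oracle calls. If
  \[
    \ell+3\le\frac{n^2}{512\,\delta}\ ,
  \]
  then there are a marked function on $n$ bits with gap at least $\delta$
  and a message $M$ with the following property. With probability at least
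  $\frac14$ over $K$, there is an $M'\ne M$ such that $H_K(M')=H_K(M)$ and
  $(M,M')$ exposes no hard collision.
\end{theorem}

\begin{proof}
  We restrict attention to $2^{\ell+1}$ of the messages. Let $F$ be a
  uniformly random function into a fixed set of $2^{n/2}$ strings.
  Independently, \emph{select} each $\xi\in\bits^n$ with probability
  $4\delta/n$. We set $\cA_F(\xi):=\{\xi\}$ if $\xi$ is selected, and
  $\cA_F(\xi):=F^{-1}(F(\xi))$ otherwise.

  For every $F$, the average of $\log|F^{-1}(F(\xi))|$ is at least $n/2$.
  Over the selection, the gap thus has mean at least $2\delta$ and
  variance at most $n^22^{-n}$. It is at least $\delta$ except with
  probability $n^62^{-n}\le\frac1{16}$.

  Fix $K$ and two messages, and list the distinct queries of the two
  evaluations in order of appearance. Call a query a \emph{repeat} if its
  answer equals an earlier answer. Given the past, this has probability at
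  most $2t\cdot2^{-n/2}$. With $k:=\lceil8(\ell+3)/n\rceil$, the
  probability of at least $k$ repeats is at most
  \[
    \bigl(4t^22^{-n/2}\bigr)^k\le2^{-kn/4}\le2^{-2\ell-6}\ .
  \]
  So, except with probability $\frac1{16}$, every pair of messages has
  fewer than $k$ repeats. For each pair, at most
  $2(k-1)\le16(\ell+3)/n$ queries then share their answer with a different
  query.

  Now choose $M$ uniformly. At most $2^\ell$ messages collide with no
  other one, so $M$ has a partner with probability at least $\frac12$. Let
  $M'$ be its first partner; this choice does not depend on the selection.
  The pair $(M,M')$ exposes a hard collision only if a query which shares
  its answer with a different query is selected. If there are fewer than
  $k$ repeats, this has probability at most
  $64(\ell+3)\delta/n^2\le\frac18$.

  With probability at least
  $\frac12-\frac1{16}-\frac1{16}-\frac18=\frac14$, the gap is therefore at
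  least $\delta$ and a suitable $M'$ exists. By averaging, we can fix $F$,
  the selection, and $M$ such that this holds with probability at least
  $\frac14$ over $K$.
\end{proof}

\appendix

\section{A gap from any one-way function}\label{sec:base}

\begin{proof}[Proof (of Proposition~\ref{prop:base})]
  We use the function from~\cite{HHRVW}. An input $\xi=(x,h,i)$ consists
  of $x\in\bits^n$, the key of a hash function $h:\bits^n\to\bits^n$, and
  an integer $i\ge0$ of $\lceil\log(n+1)\rceil$ bits. There are at most
  $2n$ values of $i$. Let $i^*:=\min(i,n)$. The output $F(\xi)$ consists
  of the first $i^*$ bits of $h(f(x))$, padded with zeros, together with
  $h$ and $i$. Let $P$ be the output distribution of $f$. We declare a
  collision $((x,h,i),(x',h,i))$ hard if $f(x')\ne f(x)$ and
  $P(f(x'))\ge2^{-i^*}$.

  Write $y\sim y'$ if $h(y)$ and $h(y')$ agree in their first $i^*$ bits.
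  Let $y:=f(x)$ and $W:=\sum_{y''\sim y}P(y'')$. The fraction of
  $F^{-1}(F(\xi))$ which lies outside $\cA_F(\xi)$ is
  \[
    \varphi=\sum_{y'\ne y,\ P(y')\ge2^{-i^*}}
       \frac{P(y')\cdot\one\{y'\sim y\}}{W}\ ,
  \]
  and $\Delta_F(\xi)=-\log(1-\varphi)\ge\varphi$. We keep only the terms
  with $P(y)\le P(y')$ and $i=\lceil\log(1/P(y'))\rceil\le n$. For these,
  $2^{-i}\le P(y')<2^{1-i}$. The event $y'\sim y$ has probability
  $2^{-i}$. Conditioned on it, three-wise independence gives
  $\ExpE[W]\le P(y)+P(y')+2^{-i}\le5\cdot2^{-i}$, and so
  $\ExpE[1/W]\ge2^i/5$. Hence
  \[
    \ExpE[\varphi]\ge\frac1{10n}
      \sum_{y\ne y',\ P(y)\le P(y')}P(y)P(y')
    \ge\frac1{20n}\Bigl(1-\sum_yP(y)^2\Bigr)\ge\frac1{40n}\ .
  \]

  To invert $y'$, choose $x$ and $i$ uniformly. If $f(x)=y'$, output $x$.
  Otherwise, choose $h$ uniformly subject to $y'\sim f(x)$, which is a
  linear condition on its key. Run the given algorithm on $(x,h,i)$, and
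  output the first part $x'$ of its answer. Let $E_{y'}$ be the event
  that, on a uniform input, the algorithm returns a hard collision with
  $f(x')=y'$. This event implies the condition imposed on $h$, and that
  condition has probability $2^{-i^*}$. The inverter thus succeeds with
  probability at least
  \[
    \sum_{y'}\ExpE\bigl[P(y')\,2^{i^*}\cdot\one\{E_{y'}\}\bigr]
    \ge\sum_{y'}\Pr[E_{y'}]=p\ .\qedhere
  \]
\end{proof}

\section{A tail bound}\label{sec:chernoff}

The following standard estimate is used in the proof of
Theorem~\ref{thm:flat}.

\begin{lemma}\label{lem:chernoff}
  Let $X_1,\dots,X_k$ be independent copies of a random variable $X$ with
  $\ExpE[2^{|X|}]\le4$. For $0<\eta\le1$,
  \[
    \Pr\Bigl[\sum_iX_i\ge k(\ExpE[X]+\eta)\Bigr]\le2^{-k\eta^2/96}\ ,
  \]
  and the same bound holds for $\sum_iX_i\le k(\ExpE[X]-\eta)$.
\end{lemma}

\begin{proof}
  For $0\le t\le\frac12$ and real $y$, Taylor's theorem and
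  $y^2/8\le e^{|y|/2}$ give
  \[
    e^{ty}\le1+ty+\tfrac12t^2y^2e^{|y|/2}\le1+ty+4t^2e^{|y|}\ .
  \]
  With $y=X\ln2$, we obtain
  $\ExpE[2^{tX}]\le1+t\ln(2)\ExpE[X]+16t^2\le2^{t\ExpE[X]+24t^2}$. By
  Markov's inequality, the first probability is at most
  $2^{k(24t^2-t\eta)}$, and we choose $t=\eta/48$. For the second, replace
  $X$ by $-X$.
\end{proof}

\end{document}
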